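\documentclass[11pt]{article}

\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HD}{\mathsf{HD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Nearly Tight Bounds for the $(p,3)$ Theorem in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of sets has the $(p,q)$ property if every $p$ of its members include $q$ with a common point. By a theorem of Alon and Kleitman, for $p\ge q\ge 3$, every such family of compact convex sets in the plane can be pierced by a bounded number $\HD_2(p,q)$ of points. Keller and Smorodinsky proved that $\HD_2(p,q)\ge p^{1+\Omega(1/q)}$. After several recent improvements, the best known bounds in the basic case $q=3$ are $p^{2-o(1)}\le \HD_2(p,3)\le p^{3+o(1)}$.

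We close this gap up to a polylogarithmic factor, showing that
\[
\Omega(p^2/\log^4 p)\le \HD_2(p,3)\le O(p^2\log^{17}p).
\]
The upper bound holds for arbitrary compact convex sets. It does not go through a fractional piercing followed by a weak epsilon-net, but combines a fixed point argument with hierarchical cuttings. The lower bound is a special case of the bound $\HD_2(p,q)=\Omega\big((p/(q^2\log^2p))^{\frac{q-1}{q-2}}\big)$, which we prove uniformly in $q$. For every fixed $q$, this improves the best known lower bound by a polylogarithmic factor.
\end{abstract}

\section{Introduction}
\label{sec:intro}

\paragraph{The $(p,q)$ theorem and the Hadwiger-Debrunner numbers.} A set of points \emph{pierces} a family $\F$ if it meets all members of $\F$. By Helly's theorem, one point pierces a finite family of convex sets in $\R^d$ whenever every $d+1$ of them intersect. Hadwiger and Debrunner~\cite{HD57} proposed to assume only the \emph{$(p,q)$ property}, namely, that every $p$ members of the family include $q$ with a common point. Alon and Kleitman~\cite{AK92} confirmed their conjecture that for $p\ge q\ge d+1$, a bounded number of points still suffices. The least number that suffices for all finite families of at least $p$ non-empty compact convex sets in $\R^d$ is the \emph{Hadwiger-Debrunner number} $\HD_d(p,q)$. It is at least $p-q+1$~\cite{HD57}. Its growth rate has remained open even in the first case, $d=2$ and $q=3$.

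\paragraph{Upper bounds via weak epsilon-nets.} Let $f_2(\eps)$ be the least number such that for every finite multiset $P$ in the plane, the convex sets containing at least $\eps|P|$ points of $P$ can be pierced by $f_2(\eps)$ points. Such a piercing set is a \emph{weak $\eps$-net}. The argument of Alon and Kleitman finds a fractional piercing of the family and then rounds it with a weak net. Its strongest known form, due to Keller, Smorodinsky and Tardos~\cite{KST18}, is
\begin{equation}\label{Eq:KST}
\HD_2(p,q)\le f_2\Big(\Omega\big(p^{-\frac{q-1}{q-2}}\big)\Big).
\end{equation}
Alon et al.~\cite{ABFK92} proved that $f_2(\eps)=O(\eps^{-2})$, and Rubin~\cite{Rubin22} improved this to $\eps^{-3/2-o(1)}$. This gives $\HD_2(p,3)\le p^{3+o(1)}$, the best bound known so far. The best lower bound on $f_2(\eps)$ is $\Omega(\frac1\eps\log\frac1\eps)$~\cite{BMN11}. The polynomially superlinear lower bounds of Bhore, Browne and Zheng~\cite{BBZ26} apply only in dimensions three and above.

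\paragraph{Lower bounds via lines and strips.} Building on a construction of Balogh and Solymosi~\cite{BS18}, Keller and Smorodinsky~\cite{KS21} showed that
\begin{equation}\label{Eq:KS}
\HD_2(p,q)\ge p^{1+\frac{1-\eta}{4q-7}}\qquad\text{for } 0<\eta<\tfrac12 \text{ and } q\le 0.01\eta\Big(\frac{\log p}{\log\log p}\Big)^{1/3}.
\end{equation}
For $q=3$, Roche-Newton~\cite{RN26} raised the exponent from $6/5$ to $5/4$. Chen, Ge and Shu~\cite{CGS26} then obtained $p^{1+\frac1{q-1}-o(1)}$ for every fixed $q$. All these constructions consist of lines. The current record is due to Keller~\cite{Keller26}, who used random thin strips to prove that for fixed $q\ge3$,
\begin{equation}\label{Eq:Keller}
\HD_2(p,q)=\Omega_q\Big(p^{\frac{q-1}{q-2}}\cdot\frac{\log\log p}{\log^7p}\Big).
\end{equation}
The exponent in~\eqref{Eq:Keller} is optimal for families of bounded VC-dimension. Keller asked whether it is optimal in general, and noted that near-linear weak nets in the plane would give a positive answer.

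\paragraph{Our results.} We answer this question for $q=3$, unconditionally.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for all $p\ge3$,
\[
c\,\frac{p^2}{\log^4p}\le \HD_2(p,3)\le C\,p^2\log^{17}p .
\]
\end{theorem}

The main new part is the upper bound, in which we did not try to optimize the power of the logarithm. Since $\HD_2(p,4)\le\HD_2(p,3)$, it also improves the bound $\HD_2(p,4)\le p^{9/4+o(1)}$ given by~\eqref{Eq:KST}. The lower bound is the case $q=3$ of our second result.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that for all $p\ge q\ge3$,
\[
\HD_2(p,q)\ge c\Big(\frac{p}{q^2\log^2p}\Big)^{\frac{q-1}{q-2}} .
\]
\end{theorem}

For fixed $q$, the power of $\log p$ lost here is $2+\frac2{q-2}\le4$, compared with $7$ in~\eqref{Eq:Keller}. Moreover, $q$ may grow with $p$. For large $p$ and $0<\eta<1$, the theorem gives $\HD_2(p,q)\ge p^{1+\frac{1-\eta}{q-2}}$ whenever $q\le c'\eta\frac{\log p}{\log\log p}$, with $c'>0$ absolute. This strengthens~\eqref{Eq:KS} in both the exponent and the range.

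The use of strips, and of tuples of strips with well-separated slopes, is due to Keller~\cite{Keller26}. As in~\cite{CGS26}, we analyze the construction with the container lemma of Campos and Samotij~\cite{CS24}. Our contribution to this part is a super-saturation statement with no logarithmic loss.

\paragraph{Piercing without a weak net.} For lines, a quadratic upper bound is easy. Take a maximal subfamily with no three concurrent lines; every other line passes through one of its at most $\binom p2$ crossing points. Two convex sets, however, cross in a region, and a third set may meet this region while missing any small set of points chosen in it.

We replace the greedy choice by a simultaneous one. If $\F$ is hard to pierce, we find a random \emph{class} of similar members of $\F$, such that any fixed set of $p^2\,\mathrm{polylog}\,p$ points is likely to be avoided by some member of the class. We draw $4p$ classes independently, and from each we take a member that avoids certain points determined by the other classes. These points are placed so that any three pairwise intersecting sets enclose one of them, and therefore have no common point.

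Several ingredients have familiar sources. Approximating a polygon from inside and outside by a subset of its sides is in the spirit of Dobkin and Kirkpatrick~\cite{DK83}. Proposition~\ref{Prop:Spread} adapts the chord argument behind the quadratic weak net~\cite{ABFK92}. Proposition~\ref{Prop:Robust} is a nonlinear variant of the usual combination of duality with $\eps$-nets~\cite{AK92,BG95}. Decompositions of the plane were used to confine thin convex sets in~\cite{Rubin22}.

\paragraph{What remains open.} We do not determine the exponent for $q\ge4$. The statement that $\HD_2(p,q)=p^{\frac{q-1}{q-2}+o(1)}$ for \emph{every} fixed $q$ is equivalent to the well-known conjecture $f_2(\eps)=\eps^{-1-o(1)}$. One direction follows from~\eqref{Eq:KST} and~\eqref{Eq:Keller}. The other follows by taking $q$ large in the standard inequality $f_2(\eps)\le\HD_2(\lceil q/\eps\rceil,q)$.

\paragraph{Organization of the paper.} Section~\ref{sec:prelim} fixes notation and states the tools we use. We prove the upper bound of Theorem~\ref{thm:main} in Section~\ref{sec:main}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

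\section{Preliminaries}
\label{sec:prelim}

\subsection{Notations}

\paragraph{Piercing number.} We write $\tau(\F)$ for the least size of a set that pierces $\F$.

\paragraph{Polygons.} A \emph{polygon} is a compact convex polygon with non-empty interior. Its \emph{$x$-range} is its projection to the $x$-axis, and its \emph{side lines} are the lines spanned by its sides. A line \emph{crosses} a polygon if it meets its interior.

\paragraph{Signs.} A point has a sign in $\{+,0,-\}$ with respect to an oriented line. The side lines of a polygon are oriented so that its interior is negative. We use two elementary facts.
\begin{itemize}
\item[(S1)] Two polygons are disjoint if and only if all the vertices of one of them are positive with respect to a single side line of the other.
\item[(S2)] A line crosses a polygon $\Delta$ if and only if two vertices of $\Delta$ have opposite non-zero signs. Suppose it does not, and let $y$ lie in the relative interior of a face of $\Delta$ (a vertex, a side, or $\Delta$ itself). Then $y$ has sign $0$ if all the vertices of this face have sign $0$. Otherwise, $y$ has the common sign of those that do not.
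\end{itemize}

\paragraph{Logarithms and constants.} We write $\log$ for the natural logarithm. The constants in asymptotic notation are absolute.

\subsection{Tools}

\begin{theorem}[Kakutani~\cite{Kak41}]\label{thm:Kakutani}
Let $X\subset\R^n$ be non-empty, compact and convex. Let $\Phi$ assign to each $x\in X$ a non-empty convex set $\Phi(x)\subset X$, and suppose that the graph of $\Phi$ is closed. Then $x\in\Phi(x)$ for some $x\in X$.
\end{theorem}

\begin{theorem}[Haussler and Welzl~\cite{HW87}]\label{thm:net}
Consider a set system of VC-dimension at most $d$, where $d\ge1$, on a finite probability space. There are $O(d)$ elements such that every set of the system with probability at least $1/10$ contains one of them.
\end{theorem}

\begin{theorem}[Chazelle~\cite{Chazelle93}; see also~\cite{Mat93}]\label{thm:cutting}
There is an absolute constant $\rho\ge2$ with the following property. Let $\Delta_0$ be a triangle, $k\in\mathbb N$, and $\sigma$ a finitely supported measure on lines with total mass at most $1$. Then there are subdivisions $\Xi_0=\{\Delta_0\},\Xi_1,\ldots,\Xi_k$ of $\Delta_0$ into polygons with at most six sides, called \emph{cells}, such that:
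\begin{enumerate}
\item $|\Xi_i|=O(\rho^{2i})$;
\item the lines crossing any given cell of $\Xi_i$ have $\sigma$-measure at most $\rho^{-i}$;
\item for $i<k$, each cell of $\Xi_i$ is the union of $O(1)$ cells of $\Xi_{i+1}$, called its \emph{children}.
\end{enumerate}
\end{theorem}

This is usually stated for unweighted lines and triangles covering the plane. To get the form above, replace each line $\ell$ by $\lfloor n\sigma(\ell)\rfloor$ lines in general position that tend to $\ell$ as $n\to\infty$, and intersect the resulting triangles with $\Delta_0$. Then pass to a subsequence along which all cells converge, and discard the limits with empty interior. Property~2 survives because crossing is an open condition.

Finally, we need a version of the hypergraph container lemma of~\cite{BMS15,ST15}. A set of vertices of a hypergraph is \emph{independent} if it contains no edge.

\begin{theorem}[Campos and Samotij~{\cite[Theorem~A]{CS24}}]\label{thm:container}
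Let $H$ be a $q$-uniform hypergraph on a finite set $W$, and let $0<\theta\le1/(8q^2)$. There is a family of subsets of $W$, called \emph{containers}, indexed by subsets of $W$ of size at most $8q^2\theta|W|$, such that:
\begin{enumerate}
\item every independent set lies in a container;
\item for every container $W'$ there is a family $\G$ of subsets of $W'$, each of size at least $2$, such that $\sum_{Y\in\G}\theta^{|Y|}\le\theta|W|$ and every edge of $H$ inside $W'$ contains a member of $\G$.
\end{enumerate}
\end{theorem}

\section{Proof of the upper bound}
\label{sec:main}

This section is devoted to the following statement.

\medskip\noindent\textbf{Theorem~\ref{thm:main} (upper bound).} Every finite family $\F$ of non-empty compact convex sets in the plane with the $(p,3)$ property satisfies $\tau(\F)=O(p^2\log^{17}p)$.

\medskip\noindent The proof has four stages.
\begin{enumerate}
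\item \emph{Approximation.} We enclose each set between two polygons with few sides. Either few points and lines distinguish between the two, or the set is easy to pierce.
\item \emph{A robust distribution.} Assuming that $\tau(\F)$ is large, we find a distribution on these approximations under which no small point set pierces a likely union of classes.
\item \emph{Blocking a triple.} We use a hierarchical cutting to locate a point enclosed by three pairwise intersecting sets.
\item \emph{Random selection.} We sample from the distribution and obtain $p$ sets with no three intersecting.
\end{enumerate}

By monotonicity we may assume that $p$ is large. Put
\[
h=\lceil5\log_2p\rceil,\quad s=36h^2,\quad D=4+2sh,\quad \eps=\frac1{240pD^2},\quad m=\frac{8h}{\eps^2},\quad M=p^7 .
\]
Then $D=\Theta(\log^3p)$, $m=\Theta(p^2\log^{13}p)\le M$, and $2^{-h}<\eps^2/4$.

We may also assume that the members of $\F$ are polygons with no vertical sides. Indeed, by compactness, replacing the sets by sufficiently small neighborhoods creates no new intersecting subfamily. Choose distinct polygons between the sets and their neighborhoods, and rotate the plane. This affects neither $\tau(\F)$ nor the $(p,3)$ property.

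\subsection{Approximation by frames}

\paragraph{Frames.} The sides of $K\in\F$ form an upper and a lower chain, each running from the leftmost vertex to the rightmost one. A \emph{frame} of $K$ is a pair $\omega=(K,J)$, where $J$ is a set of sides that includes the first and the last side of each chain. Let $C_\omega$ be the convex hull of the sides in $J$. Let $U_\omega$ be the intersection of the closed half-planes that contain $K$ and are bounded by their lines. Then
\[
C_\omega\subset K\subset U_\omega ,
\]
and these three polygons have the same $x$-range. Let $\Omega$ be the finite set of all frames with $K\in\F$ and $|J|\le D$.

\paragraph{Ears.} Let $g,g'\in J$ lie on the same chain, and suppose that they are consecutive in $J$ but not adjacent in $K$. The side of $C_\omega$ joining them, together with the lines of $g$ and $g'$, bounds a triangle. We call this side the \emph{base}, and the triangle minus its base an (upper or lower) \emph{ear}. The projection of an ear to the $x$-axis is an open interval, its \emph{span}. The ears partition $U_\omega\setminus C_\omega$, and there are at most $|J|$ of them. Ears on the same chain have disjoint spans.

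\paragraph{Tests.} A \emph{test} is a point or a line. It \emph{clips} an ear of $\omega$ if it meets the ear and misses $C_\omega$. It is \emph{ambiguous} for $\omega$ if it clips some ear, that is, if it meets $U_\omega$ but not $C_\omega$. We record three observations.
\begin{itemize}
\item[(E1)] An ear $E$ is the part of $U_\omega$ strictly beyond the line of its base, and this line meets $U_\omega$ only in the base. Hence $U_\omega\setminus E$ is convex, and every segment from $E$ to $U_\omega\setminus E$ meets the base.
\item[(E2)] Consequently, a test clips $E$ if and only if it meets $E$ and misses its base, and no test clips two ears.
\item[(E3)] If a test clips an upper ear, then each of its points with abscissa in the $x$-range of $K$ lies above $C_\omega$. The symmetric statement holds for lower ears.
\end{itemize}
The \emph{tests of $\omega$} are the vertices and side lines of $C_\omega$ and $U_\omega$. A frame in $\Omega$ has at most $3D$ point tests and at most $3D$ line tests.

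\begin{proposition}\label{Prop:Pair}
Suppose that no test of either of the frames $\omega,\omega'$ is ambiguous for the other. If $U_\omega\cap U_{\omega'}\ne\emptyset$, then $C_\omega\cap C_{\omega'}\ne\emptyset$.
\end{proposition}

\begin{proof}
We claim that if $B\in\{C_{\omega'},U_{\omega'}\}$ meets $U_\omega$, then it meets $C_\omega$. Suppose not. Then $U_\omega$ has points both in $B$ and outside it, so some side $g$ of $B$ meets $U_\omega$. If an endpoint of $g$ lies in $U_\omega$, this endpoint is ambiguous for $\omega$. Otherwise, the line of $g$ meets $U_\omega$ only within $g$, so this line is ambiguous for $\omega$. Both cases contradict the hypothesis.

By the claim, $U_{\omega'}$ meets $C_\omega$. Applying the claim with the roles reversed and $B=C_\omega$ shows that $C_\omega$ meets $C_{\omega'}$.
\end{proof}

For the rest of this subsection, let $\sigma$ be a finitely supported measure on tests with total mass at most $1$. The \emph{weight} of an ear is the measure of the tests that clip it. A frame is \emph{tight} if all its ears have weight at most $\eps$, and \emph{spread} if at least $s$ of its ears have weight at least $\eps$.

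\begin{proposition}\label{Prop:Frame}
Every $K\in\F$ has a frame in $\Omega$ that is tight or spread.
\end{proposition}

\begin{proof}
We first show how to halve an ear. Let $g_1,g_2,\ldots$ be the sides of a chain in order, and let $w(i,j)$ be the weight of the ear between $g_i$ and $g_j$, with $w(i,i+1)=0$. By~(E2), this does not depend on the rest of the frame. Adding a side to a frame enlarges $C_\omega$ and shrinks $U_\omega$. So, again by~(E2),
\[
w(i,l)+w(l,j)\le w(i,j)\qquad\text{for } i<l<j .
\]
Suppose that $w=w(i,j)>0$, and take the largest $l\in(i,j)$ with $w(i,l)\le w/2$. If $l+1<j$, then $w(l+1,j)\le w-w(i,l+1)<w/2$. Thus, adding $g_l$ and $g_{l+1}$ replaces the ear by at most two ears, each of weight at most $w/2$.

Start with the first and last sides of the two chains. As long as the frame is neither tight nor spread, halve all its ears of weight greater than $\eps$. Each such round adds fewer than $2s$ sides. After $i$ rounds, all weights are at most $\max(\eps,2^{-i})$. Hence the process stops within $h$ rounds, with at most $4+2sh=D$ sides.
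\end{proof}

\begin{proposition}\label{Prop:Spread}
There is a set $N$ of at most $m$ points that meets $C_\omega$ for every spread frame $\omega\in\Omega$.
\end{proposition}

\begin{proof}
We assign the spread frames to vertical lines and pierce them on these lines.

\paragraph{Step 1: A tree of intervals.} Define the \emph{pivot} of an ordered pair of points to be the abscissa of the first one. The pivot of a pair of non-parallel lines is the abscissa of their intersection. Let $\lambda$ be the image of $\sigma\otimes\sigma$, restricted to such pairs, under the pivot map. It has total mass at most $1$.

Build a binary tree of depth $h$ whose nodes are open intervals, with root $\R$. Each internal node $I$ is split at a point $x_I\in I$ into two children of $\lambda$-measure at most $\lambda(I)/2$ each. Every leaf has measure less than $\eps^2/4$.

\paragraph{Step 2: Pairs of heavy ears.} Let $\omega=(K,J)$ be spread. By the pigeonhole principle, we can mark $s/4=9h^2$ ears on one chain and choose one kind of test (points or lines), so that each marked ear is clipped by tests of this kind of measure at least $\eps/2$. For marked ears $E$ to the left of $E'$, let $P(E,E')$ be the set of pairs $(e,e')$ of this kind such that $e$ clips $E$ and $e'$ clips $E'$. Its measure is at least $\eps^2/4$.

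The pivot of every such pair lies in the convex hull of the two spans. This is clear for points. For lines, suppose that the ears are upper, and take $u\in e\cap E$ and $u'\in e'\cap E'$. At the abscissa of $u$, the line $e'$ is above $C_\omega$ by~(E3) and outside $E$ by~(E2), so it passes above $u$. Likewise, $e$ passes above $u'$. Hence the two lines cross between the abscissae of $u$ and $u'$.

It follows that no leaf contains the spans of two marked ears.

\paragraph{Step 3: Assigning $\omega$ to a node.} We claim that some internal node $I$ is contained in the $x$-range $[\alpha,\beta]$ of $K$ and has a marked span inside each of its children.

Suppose not, and let $a(I)$ be the number of marked spans contained in $I$. For an internal node, $a(I)$ exceeds the sum over its children by at most $1$. If $I\subset[\alpha,\beta]$, then one of its children contributes $0$, so $a(I)\le h+1$ by induction from the leaves. The same bound therefore holds for every node that is a leaf or contains neither $\alpha$ nor $\beta$. The other nodes form a subtree with at most $2h$ nodes, which includes the root and has at most $2h+1$ children outside it. This gives
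\[
9h^2=a(\R)\le2h+(2h+1)(h+1)\le8h^2,
\]
a contradiction.

Assign $\omega$ to such a node $I$, and fix marked ears $E,E'$ with spans in its left and right child, respectively. Write $P_\omega=P(E,E')$. All pairs in $P_\omega$ have their pivot in $I$.

\paragraph{Step 4: Piercing on a vertical line.} Consider the frames assigned to $I$ whose marked ears are upper, and let $L$ be the line $x=x_I$. We claim that if two of them, $\omega$ and $\tilde\omega$, share a pair $(e,e')\in P_\omega\cap P_{\tilde\omega}$, then the intervals $C_\omega\cap L$ and $C_{\tilde\omega}\cap L$ intersect.

Take $u\in e\cap E$ and $u'\in e'\cap E'$, where $E,E'$ are the ears fixed for $\omega$, and let $z$ be the point where the segment $uu'$ meets $L$. Then $z\in U_\omega$, and $z$ is in neither $E$ nor $E'$. By~(E1) it lies in no other ear either, so $z\in C_\omega$.

Since $I$ lies in the $x$-range of $C_{\tilde\omega}$, this polygon has points with the same abscissae as $u$ and $u'$. By~(E3) for $\tilde\omega$, they lie below $u$ and $u'$. The segment joining them meets $L$ below $z$. Thus $C_{\tilde\omega}\cap L$ has a point below a point of $C_\omega\cap L$. The converse holds by symmetry, and the claim follows.

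Pairwise disjoint intervals therefore have pairwise disjoint sets $P_\omega$, so there are at most $4\lambda(I)/\eps^2$ of them. For intervals on a line, the piercing number equals the largest number of disjoint members. Hence $4\lambda(I)/\eps^2$ points pierce all these frames. Treating lower ears in the same way and summing over the $h$ levels of internal nodes gives $|N|\le 8h/\eps^2=m$.
\end{proof}

\subsection{A robust distribution on frames}

\paragraph{Types.} A \emph{system} is a finite set of points and oriented lines. Number the vertices and sides of $C_\omega$ and of $U_\omega$ clockwise, starting from the leftmost vertex. The \emph{type} of $\omega\in\Omega$ with respect to a system records:
\begin{itemize}
\item the numbers of vertices of $C_\omega$ and $U_\omega$;
\item the sign of each of these vertices with respect to each line of the system;
\item the sign of each point of the system with respect to each side line of $C_\omega$ and $U_\omega$.
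\end{itemize}
We identify a type with the set of frames in $\Omega$ that have it. With respect to a system of size at most $t$, where $t\ge2$, a point has $O(t^2)$ possible sign vectors, and so does an oriented line. Hence there are at most $t^{O(D)}$ types.

\paragraph{Cheap sets.} A set $R\subset\Omega$ is \emph{cheap} if it is a union of types for some system of size at most $M$, and the family $\{K:(K,J)\in R\}$ can be pierced by at most $m$ points. Different cheap sets may use different systems.

\paragraph{The measure induced by a distribution.} For a probability distribution $\nu$ on $\Omega$, define
\[
\sigma_\nu(e)=\frac1{6D}\Pr_{\omega\sim\nu}[\,e\text{ is a test of }\omega\,].
\]
This measure on tests has total mass at most $1$ and depends linearly on $\nu$. For every set $X$ of tests,
\begin{equation}\label{Eq:sigma}
\Pr_{\omega\sim\nu}[\,\omega\text{ has a test in }X\,]\le6D\,\sigma_\nu(X).
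\end{equation}

We want frames that are tight with respect to their own distribution. This circular requirement is the reason for using a fixed point theorem.

\begin{proposition}\label{Prop:Robust}
There is an absolute constant $C_0$ such that if $\tau(\F)>C_0mD\log p$, then some distribution $\nu$ on $\Omega$ satisfies:
\begin{enumerate}
\item $\nu(R)\le1/10$ for every cheap set $R$;
\item a frame drawn from $\nu$ is tight with respect to $\sigma_\nu$ with probability at least $9/10$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Q$ be the finite collection of cheap sets; note that $\emptyset\in\Q$. For a distribution $\pi$ on $\Q$, write $\pi[\omega]=\Pr_{R\sim\pi}[\omega\in R]$.

\paragraph{Step 1: For every $\pi$, some $K\in\F$ has $\pi[\omega]\le1/10$ for all its frames $\omega\in\Omega$.} Consider the set system on $\Q$ formed by the sets $\{R\in\Q:\omega\in R\}$, for $\omega\in\Omega$. If it shatters $R_1,\ldots,R_d$, then there are at least $2^d$ types with respect to the union of their systems. So $2^d\le(dM)^{O(D)}$, which gives $d=O(D\log p)$.

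By Theorem~\ref{thm:net}, there are $O(D\log p)$ cheap sets whose union contains every frame with $\pi[\omega]\ge1/10$. If every $K\in\F$ had such a frame, the piercing sets of these cheap sets would together pierce $\F$ with $O(mD\log p)$ points. This is impossible when $C_0$ is large.

\paragraph{Step 2: The fixed point.} For distributions $\nu$ on $\Omega$ and $\pi$ on $\Q$, let $G(\nu,\pi)$ be the set of frames $\omega\in\Omega$ that have $\pi[\omega]\le1/10$ and are tight or spread with respect to $\sigma_\nu$. It is non-empty by Step~1 and Proposition~\ref{Prop:Frame}.

Let $\Phi(\nu,\pi)$ consist of the pairs of distributions $(\nu',\pi')$ such that $\nu'$ is supported on $G(\nu,\pi)$ and $\pi'$ maximizes $\E_{R\sim\pi'}\nu(R)$. This set is non-empty and convex. For each $\omega$, the condition $\omega\in G(\nu,\pi)$ is closed in $(\nu,\pi)$, since it is a finite union of finite systems of non-strict linear inequalities. Hence $\Phi$ has a closed graph, and Theorem~\ref{thm:Kakutani} gives a pair $(\nu,\pi)\in\Phi(\nu,\pi)$. For this pair,
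\[
\max_{R\in\Q}\nu(R)=\E_{R\sim\pi}\nu(R)=\E_{\omega\sim\nu}\pi[\omega]\le1/10 ,
\]
which is the first assertion.

\paragraph{Step 3: Spread frames are rare.} Let $N$ be the set given by Proposition~\ref{Prop:Spread} for $\sigma_\nu$. The set $\{\omega\in\Omega:C_\omega\cap N\ne\emptyset\}$ is a union of types with respect to the system $N$, and its polygons are pierced by $N$. So it is cheap, and it contains all spread frames. Every other frame in the support of $\nu$ is tight. The second assertion now follows from the first.
\end{proof}

\subsection{Blocking a triple}

Let $\Xi_0,\ldots,\Xi_k$ be subdivisions of a triangle $\Delta_0$ as in Theorem~\ref{thm:cutting}. For a cell $\Delta\in\Xi_i$ with $i<k$, consider the side lines of its children, and let $Z(\Delta)$ be the set of points of $\Delta$ that lie on at least two of these lines. Then $|Z(\Delta)|=O(1)$, and $Z(\Delta)$ contains all vertices of the children.

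\begin{proposition}\label{Prop:Triple}
Let $K_1,K_2,K_3$ be convex sets with a common point, and let $C_j\subset K_j$ be pairwise intersecting polygons in the interior of $\Delta_0$. Call a cell \emph{active} if, for each $j$, some side line of $C_j$ crosses it. Suppose that $Z(\Delta)$ is disjoint from $K_1\cup K_2\cup K_3$ for every active cell $\Delta\in\Xi_0\cup\dots\cup\Xi_{k-1}$. Then some cell of $\Xi_k$ is active.
\end{proposition}

\begin{proof}
Choose a point in each of the three pairwise intersections of $C_1,C_2,C_3$. They span a possibly degenerate triangle $T$ with closed sides $t_j\subset C_j$. Let $z\in K_1\cap K_2\cap K_3$. Every point of $T$ lies on a segment from $z$ to a side of $T$, so
\[
T\subset K_1\cup K_2\cup K_3 .
\]
We show by induction on $i$ that some active cell of $\Xi_i$ meets all of $t_1,t_2,t_3$. For $i=0$, take $\Delta_0$. Let $\Delta\in\Xi_i$ be such a cell, with $i<k$. By hypothesis, $Z(\Delta)\cap T=\emptyset$.

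\paragraph{Finding a child that meets the three sides.} Start with $Q=\Delta$ and go over the side lines of the children one by one. Whenever such a line $\ell$ crosses $Q$, we replace $Q$ by one of the two closed parts into which $\ell$ cuts it, so that $Q$ still meets $t_1,t_2,t_3$. This is possible for the following reason.

If $\ell\cap Q$ misses $T$, then the convex set $Q\cap T$ lies in one part, and we keep that part. Otherwise, the segment $\ell\cap T$ meets the chord $\ell\cap Q$. It does not contain the endpoints of the chord, since these belong to $Z(\Delta)$. Hence $\ell\cap T\subset Q$. A line that meets a triangle meets at least two of its closed sides, so both parts meet these two sides. We keep a part that meets the third side.

At the end, none of the lines crosses $Q$, so $Q$ lies in a child $\Delta'$, which meets $t_1,t_2,t_3$.

\paragraph{This child is active.} Suppose that no side line of $C_j$ crosses $\Delta'$. Take $y\in\Delta'\cap C_j$, and consider the face of $\Delta'$ that contains $y$ in its relative interior. The point $y$ is non-positive with respect to every side line of $C_j$. By~(S2), so are the vertices of this face. They thus belong to $C_j\subset K_j$, although they lie in $Z(\Delta)$. This contradiction completes the induction.
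\end{proof}

\subsection{Proof of the upper bound in Theorem~\ref{thm:main}}

\begin{proof}
Since $mD\log p=O(p^2\log^{17}p)$, it suffices to derive a contradiction from the assumption $\tau(\F)>C_0mD\log p$. Let $\nu$ be the distribution given by Proposition~\ref{Prop:Robust}.

\paragraph{Step 1: The cutting.} Take a triangle $\Delta_0$ that contains every $U_\omega$, $\omega\in\Omega$, in its interior. Apply Theorem~\ref{thm:cutting} to the restriction of $\sigma_\nu$ to lines, with $k$ the least integer such that $\rho^k\ge p^3$. For each point $v\in\Delta_0$, fix a cell $\Delta(v)\in\Xi_k$ containing it.

From now on, types are taken with respect to the system of all vertices and side lines of all the cells. Its size is $O(p^6)\le M$. Say that a frame \emph{crosses} a cell if one of its line tests does. By~(S2), frames of the same type cross the same cells. By~\eqref{Eq:sigma},
\begin{equation}\label{Eq:cross}
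\Pr_{\omega\sim\nu}[\,\omega\text{ crosses }\Delta\,]\le6D\rho^{-i}\qquad\text{for all }\Delta\in\Xi_i .
\end{equation}

\paragraph{Step 2: Sampling.} Draw $\omega_1,\ldots,\omega_{4p}$ independently from $\nu$. For each index $a$, let $S_a$ be the union of the sets $Z(\Delta)$ over all cells $\Delta\in\Xi_0\cup\dots\cup\Xi_{k-1}$ that are crossed by $\omega_b$ for at least two indices $b\ne a$. Note that \emph{$S_a$ is independent of $\omega_a$}. By~\eqref{Eq:cross},
\begin{equation}\label{Eq:Sa}
\E|S_a|\le(4p)^2\sum_{i<k}O(\rho^{2i})\,(6D\rho^{-i})^2=O(p^2D^2\log p)=o(m).
\end{equation}
Call $a$ \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(a)] Some frame $\tilde\omega_a=(K_a,J_a)$ of the same type as $\omega_a$ has $K_a\cap S_a=\emptyset$.
\item[(b)] For all $b\ne a$, no test of $\omega_b$ is ambiguous for $\omega_a$.
\item[(c)] For all $b\ne a$ and all point tests $v$ of $\omega_a$, the frame $\omega_b$ does not cross $\Delta(v)$.
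\item[(d)] No cell of $\Xi_k$ is crossed by $\omega_a$ and by $\omega_b$ for two indices $b\ne a$.
\end{enumerate}

\paragraph{Step 3: Many indices are good.} We bound the probability that each condition fails.

For a fixed set $S$ of at most $m$ points, take the union of all the types in which every frame $(K,J)$ has $K\cap S\ne\emptyset$. This union is cheap, so it has $\nu$-measure at most $1/10$. Conditioning on $S_a$, and applying Markov's inequality to~\eqref{Eq:Sa}, we see that (a) fails with probability at most $1/10+o(1)$.

If $\omega_a$ is tight, the tests ambiguous for it have $\sigma_\nu$-measure at most $D\eps$. By~\eqref{Eq:sigma}, (b) fails with probability at most $1/10+4p\cdot6D\cdot D\eps=1/5$.

By~\eqref{Eq:cross}, (c) fails with probability at most $4p\cdot3D\cdot6D\rho^{-k}=o(1)$. Similarly, (d) fails with probability at most
\[
(4p)^2\cdot O(\rho^{2k})\,(6D\rho^{-k})^3=O(D^3/p)=o(1).
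\]

Each index is therefore good with probability at least $1/2$. Fix an outcome with at least $2p$ good indices, and for each of them fix $\tilde\omega_a=(K_a,J_a)$ as in~(a).

\paragraph{Step 4: Pairs of good indices.} Let $a\ne b$ be good. We claim that
\begin{equation}\label{Eq:pair}
K_a\cap K_b\ne\emptyset\quad\Longrightarrow\quad C_{\tilde\omega_a}\cap C_{\tilde\omega_b}\ne\emptyset .
\end{equation}
Let $v$ be a point test of $\omega_a$ and $\ell$ a line test of $\omega_b$, and let $\tilde v$ and $\tilde\ell$ be the corresponding tests of $\tilde\omega_a$ and $\tilde\omega_b$. Since the types agree, $v$ and $\tilde v$ lie in the relative interior of the same face of $\Delta(v)$, and $\ell$ and $\tilde\ell$ give the same signs to the vertices of $\Delta(v)$. By~(c), $\ell$ does not cross this cell. So by~(S2), the sign of $\tilde v$ with respect to $\tilde\ell$ equals that of $v$ with respect to $\ell$. The same holds with $a$ and $b$ interchanged.

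By~(S1), passing from $(\omega_a,\omega_b)$ to $(\tilde\omega_a,\tilde\omega_b)$ thus changes neither whether the outer polygons intersect nor whether the inner polygons intersect. Now suppose that $K_a$ meets $K_b$. Then $U_{\tilde\omega_a}$ meets $U_{\tilde\omega_b}$, so $U_{\omega_a}$ meets $U_{\omega_b}$. By~(b) and Proposition~\ref{Prop:Pair}, $C_{\omega_a}$ meets $C_{\omega_b}$, and~\eqref{Eq:pair} follows.

\paragraph{Step 5: Triples of good indices.} Suppose that $a,b,c$ are distinct good indices and that $K_a\cap K_b\cap K_c\ne\emptyset$. By~\eqref{Eq:pair}, the polygons $C_{\tilde\omega_a},C_{\tilde\omega_b},C_{\tilde\omega_c}$ intersect pairwise. A cell $\Delta$ that is active for them is crossed by $\omega_a$, $\omega_b$ and $\omega_c$. If its level is less than $k$, then $Z(\Delta)\subset S_a\cap S_b\cap S_c$, so $Z(\Delta)$ misses $K_a\cup K_b\cup K_c$ by~(a). Proposition~\ref{Prop:Triple} now gives an active cell in $\Xi_k$, contrary to~(d).

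Hence no point lies in $K_a$ for three good indices $a$. In particular, no member of $\F$ occurs more than twice among these sets. They therefore include $p$ distinct members of $\F$ with no three intersecting, which contradicts the $(p,3)$ property.
\end{proof}

\section{Proof of the lower bound}
\label{sec:lower}

We now turn to the second theorem.

\medskip\noindent\textbf{Theorem~\ref{thm:lower}.} For all $p\ge q\ge3$ we have $\HD_2(p,q)\ge c\,\big(p/(q^2\log^2p)\big)^{\frac{q-1}{q-2}}$.

\medskip\noindent Let $V=[n]^2$, and associate with each $(a,b)\in V$ the strip
\[
S_{a,b}=\{(x,y)\in\R^2:|y-ax-b|\le1/2\}.
\]
Let $\h$ be the $q$-uniform hypergraph on $V$ whose edges are the $q$-sets that lie within vertical distance $1/2$ of some non-vertical line $b=\alpha a+\beta$. The strips of such an edge all contain the point $(-\alpha,\beta)$. Put
\[
\gamma=\frac{q-2}{q-1},\qquad f=10^8\,q\,n^{\gamma}.
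\]

\subsection{A super-saturation property of $\h$}

\begin{proposition}\label{Prop:Super}
For every $W\subset V$ with $|W|\ge qnf$, there is a random edge $R\subset W$ of $\h$ such that
\[
\Pr[Y\subset R]\le\frac{f^{|Y|-1}}{|W|^{|Y|}}\qquad\text{for all } Y\subset W \text{ with } |Y|\ge2 .
\]
\end{proposition}

\begin{proof}
Write $N=|W|$, and let $a_v$ denote the first coordinate of $v\in V$.

\paragraph{Step 1: Two separated parts.} Sort $W$ by first coordinate and take four consecutive blocks $W_1,\ldots,W_4$, each of size $\lfloor N/4\rfloor\ge N/5$. Reflecting if necessary, assume that the horizontal width $r$ of $W_2$ is at most that of $W_3$. Since $|W_2|>n$, we have $r\ge1$.

Put $A=W_2$, $B=W_4$ and $a_0=\min_{u\in A}a_u$. Then $a_v-a_0\ge2r$ for all $v\in B$. Partition $B$ into the non-empty sets
\[
B_\delta=\{v\in B:\delta/2<a_v-a_0\le\delta\},
\]
where $\delta<2n$ is a power of $2$. For $u\in A$ and $v\in B_\delta$, we have $\delta/4<a_v-a_u\le\delta$.

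\paragraph{Step 2: Tubes.} A \emph{tube} is a triple $T=(\delta,i,i')$, where $\delta$ is as above and $i,i'$ are integers with $|i|\le5n$. Let $A_T\subset A$ and $B_T\subset B_\delta$ consist of the points within vertical distance $1/2$ of the line $b=\frac i\delta(a-a_0)+i'$. A tube contains at most two points from each column. We need three counts.

First, every pair $(u,v)\in A\times B_\delta$ lies in $A_T\times B_T$ for some tube $T$. To see this, take the line through $u$ and $v$, whose slope is at most $4n/\delta$ in absolute value, and round its heights at $a_0$ and $a_0+\delta$ to the nearest integers.

Second, two points at horizontal distance $d\ge1$ lie together in at most $6\delta/d$ tubes with a given $\delta$. Indeed, there is no such tube unless $d\le\delta$, and then there are at most $2\delta/d+1\le3\delta/d$ choices of $i$, each with at most two choices of $i'$. So a pair in $A\times B$ lies in at most $24$ tubes, and any pair at horizontal distance $d\ge1$ lies in at most $24n/d$ tubes.

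Third, each $v\in B$ lies in at most $2(10n+1)\le22n$ tubes.

Call $T$ \emph{rich} if $B_T\ne\emptyset$ and $|A_T|\ge t_0:=|A|/(44n)$. Note that $t_0\ge N/(220n)\ge2q$. By the first and third counts,
\[
\Sigma:=\sum_{T\text{ rich}}|A_T||B_T|\ge|A||B|-22nt_0|B|\ge N^2/50 .
\]

\paragraph{Step 3: The random edge.} Choose a rich tube $T$ with probability $|A_T||B_T|/\Sigma$. Let $X$ be the larger of $A_T,B_T$ and $X'$ the other one, and put $t=|X|\ge t_0$. Sort $X$ by first coordinate and take $2q$ consecutive blocks of size $g=\lfloor t/(2q)\rfloor\ge t/(4q)$. Form $R$ by choosing, uniformly and independently, one point from $X'$ and one point from each of the blocks $1,3,\ldots,2q-3$.

Then $R$ is an edge of $\h$. Any two of its points in $X$ have a full block between them, so their horizontal distance is at least $g/2\ge t_0/(8q)$.

\paragraph{Step 4: Bounding $\Pr[Y\subset R]$.} Let $j=|Y|$; we may assume that $2\le j\le q$.

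Suppose first that $Y$ meets both $A$ and $B$. At most $24$ tubes contribute, each at most
\[
\frac{t|X'|}{\Sigma}\cdot\frac1{|X'|}\Big(\frac{4q}t\Big)^{j-1}\le\frac{50(4q)^{j-1}t_0^{2-j}}{N^2}.
\]
Hence $\Pr[Y\subset R]\le1200\,(880q)^{j-1}n^{j-2}/N^j$. This is at most $f^{j-1}/N^j$, because $j-2\le\gamma(j-1)$ for $j\le q$.

Otherwise, a tube contributes only if $Y\subset X$, $j\le q-1$, and the points of $Y$ are at horizontal distance at least $t_0/(8q)$ from each other. There are at most $192qn/t_0$ such tubes, each contributing at most
\[
\frac{t|X'|}{\Sigma}\Big(\frac{4q}t\Big)^{j}\le\frac{50(4q)^{j}t_0^{2-j}}{N^2}.
\]
Using $N\ge q^2n^{1+\gamma}$, we get
\[
\Pr[Y\subset R]\le\frac{38400\,q^2n\,(880qn)^{j-1}}{N^{j+1}}\le\frac{38400\,(880q)^{j-1}n^{j-1-\gamma}}{N^j}.
\]
This is again at most $f^{j-1}/N^j$, because $j-1-\gamma\le\gamma(j-1)$ for $j\le q-1$.
\end{proof}

\subsection{Containers for the independent sets of $\h$}

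\begin{proposition}\label{Prop:Containers}
For $n\ge2$, there are at most $\exp(O(qf\log^2n))$ subsets of $V$, each of size less than $2qnf$, such that every independent set of $\h$ lies in one of them.
\end{proposition}

\begin{proof}
Let $W\subset V$ have $|W|\ge2qnf$, and put $\theta=8f/|W|$. Since $n^2\ge|W|$, we have $n\ge2qf\ge32q$, and so $\theta\le4/(qn)\le1/(8q^2)$. Apply Theorem~\ref{thm:container} to the edges of $\h$ inside $W$. It gives at most $(n^2+1)^{64q^2f}$ containers.

We claim that every container $W'$ has $|W'|<|W|/2$. Otherwise $f/|W'|\le\theta/4$, and Proposition~\ref{Prop:Super} provides a random edge $R\subset W'$. This edge always contains a member of the family $\G$ of Theorem~\ref{thm:container}, so
\[
1\le\sum_{Y\in\G}\Pr[Y\subset R]\le\frac1f\sum_{Y\in\G}\Big(\frac\theta4\Big)^{|Y|}\le\frac{\theta|W|}{16f}=\frac12 ,
\]
which is absurd.

Start from $V$, and in each round replace every set of size at least $2qnf$ by its containers. If round $i$ takes place, then $n^2/2^{i-1}\ge2qnf$, so $2^i\le n^{1/(q-1)}$. Thus there are $O(\log n/q)$ rounds, and each multiplies the number of sets by at most $\exp(O(q^2f\log n))$.
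\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Let $\xi=p/(q^2\log^2p)$ and $n=\lfloor c_1\xi^{1/\gamma}\rfloor$, where $c_1\in(0,1)$ is a small absolute constant. If $p$ is bounded, or $\xi\le1$, or $n<p$, then the assertion follows from $\HD_2(p,q)\ge p-q+1$. So assume that $p$ is large and $n\ge p$.

Since $\gamma\ge1/2$, we have $n\le p^2$ and $n^\gamma\le\sqrt{c_1}\,\xi$. Therefore
\begin{equation}\label{Eq:choice}
qf\log^2n\le4\cdot10^8\sqrt{c_1}\;p .
\end{equation}
Form $X\subset V$ by keeping each point independently with probability $(\log n)/n$. We use the bound $\Pr[Z\ge t]\le(e\,\E Z/t)^t$ for a binomial variable $Z$ and $t\ge\E Z$. Each of the following holds with probability $1-o(1)$.

\paragraph{The sample is large.} By Chernoff's inequality, $|X|\ge\frac12n\log n\ge p$.

\paragraph{The sample has no independent set of size $p$.} Each set given by Proposition~\ref{Prop:Containers} contains at most $2qf\log n$ points of $X$ in expectation. By~\eqref{Eq:choice}, if $c_1$ is small enough, it contains $p$ or more with probability at most $e^{-p}$, and the number of these sets is at most $e^{p/2}$. A union bound applies.

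\paragraph{No point lies in $20\log n$ sampled strips.} A point of the plane lies in at most two strips of each slope, and hence in at most $2\log n$ sampled strips in expectation. It lies in $20\log n$ or more with probability at most $(e/10)^{20\log n}\le n^{-20}$. It suffices to check one point in each of the $O(n^4)$ faces of the arrangement of the boundary lines of all the strips.

\medskip Fix $X$ with these three properties. Its strips form a family of at least $p$ convex sets that has the $(p,q)$ property and needs at least $|X|/(20\log n)\ge n/40$ piercing points. Intersecting the strips with a sufficiently large square makes them compact, keeps them distinct, and preserves all their intersecting subfamilies. Hence $\HD_2(p,q)\ge n/40=\Omega(\xi^{1/\gamma})$.
\end{proof}

Taking $q=3$ gives the lower bound in Theorem~\ref{thm:main}.

\end{document}
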